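\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title{Most non-Siegel Fatou components are small for every polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the diameters of the attracting and parabolic Fatou components of an arbitrary polynomial tend to zero, even in the presence of Cremer points or Siegel disks. Along the way we prove that the boundary of a polynomial Siegel disk contains no periodic point.
\end{abstract}

\maketitle

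\section{Introduction}

Let $f:\C\to\C$ be a polynomial of degree at least two. Zeng \cite{Ze} showed that only finitely many Julia components of $f$ have diameter greater than a given $\epsilon>0$, and that the same holds for Fatou components when $f$ has no irrationally neutral cycle. He conjectured that this hypothesis is superfluous. We remove it for all Fatou components whose orbit ends in an attracting or parabolic basin. Such components will be called \emph{non-Siegel}.

\begin{thm}\label{th:main}
Let $f$ be any polynomial of degree at least two and let $\epsilon>0$. Then only finitely many non-Siegel Fatou components of $f$ have diameter greater than $\epsilon$.
\end{thm}

Thus the conjecture holds for every polynomial without Siegel disks, whatever its Cremer points. Siegel disks are allowed in Theorem \ref{th:main}, but we do not prove that their own preimages shrink. That part of the conjecture is not settled here.

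The obstacle identified in \cite{Ze} is that a Fatou component may touch, at a periodic point, a small Julia set containing a Cremer point. Its preimages, the ``carrots'', then have infinite hyperbolic diameter, and a critical orbit may accumulate at their tips. We get around this by controlling all inverse branches at the point of contact. A \emph{pullback of order $n\ge0$} of a domain $B$ is a component of $f^{-n}(B)$. A point $x$ is \emph{stable} if for every $\epsilon>0$ it has a neighborhood all of whose pullbacks have diameter less than $\epsilon$.

\begin{thm}\label{th:stable}
Let $f$ be a polynomial with connected Julia set. Then every repelling periodic point is stable, and so is every non-periodic point on the boundary of a bounded periodic non-Siegel Fatou component.
\end{thm}

This requires knowing that the rotation around a neutral point cannot spread as far as another periodic point.

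\begin{thm}\label{th:H}
Let $\alpha$ be an irrationally neutral fixed point of a polynomial $f$. There is a continuum $H\ni\alpha$ with $f(H)=H$ which contains a critical point and no periodic point other than $\alpha$. If $\alpha$ has a Siegel disk, then $H$ contains its closure. In particular, no periodic point lies on the boundary of a Siegel disk of a polynomial.
\end{thm}

In degree two, such a continuum comes from the pseudo-Siegel bounds of Dudko and Lyubich \cite{DLy}. Dudko, Luo and Zhang \cite{DLZ} recently extended these bounds to Zakeri polynomials, whose critical points all lie on the boundary of the Siegel disk. Our results depend on that preprint, through Theorem \ref{th:DLZ} below and the necessity of the Brjuno condition. We pass to arbitrary polynomials by a maximum principle, an idea used by Zhang \cite{Zh2} and by Buff, Ch\'eritat and Roesch \cite{BCR} for particular functions. On preimages of Siegel disks, the closest result is that of Dudko and Lim \cite{DLi} for quadratic polynomials; for bounded type see \cite{WYZZ,Ya}.

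Our construction of a periodic chain follows the coding tree method of Przytycki and Zdunik \cite{PZ}, with Lyubich's count of inverse branches \cite{Ly} and a counting lemma as in \cite{Mi}. Trees grown from hedgehogs also appear in \cite{SS}. We build nice sets in the spirit of \cite{RL}, and the first entry arguments are close to those of \cite{RY,Ze}.

\medskip
\emph{Sketch of the proof of Theorem \ref{th:main}.} We perturb the rotation number of a neutral fixed point to numbers of bounded type, and let $H$ be a limit of the resulting Siegel disks. The maximum principle carries three estimates from Zakeri polynomials to these perturbations.

Next we find a chain of preimages of $H$ converging to a repelling periodic point. Together with an external ray it joins $H$ to infinity, and this keeps a given periodic point $\beta$ away from the neutral one.

A fixed point theorem for plane continua then yields small neighborhoods of the preimages of $\beta$ whose boundaries never return. Such neighborhoods imply stability. The other boundary points of a basin are handled with the puzzle of Roesch and Yin, and stability along the boundary forces the preimages of the basin to shrink.

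\section{Invariant continua at neutral points}\label{sec:H}

In this section we construct $H$ and establish the three properties of it that are needed later.

We write $K_f$ and $J_f$ for the filled Julia set and the Julia set, and $P_f$ for the union of the forward orbits of the critical values. The \emph{hull} $\wh X$ of a compact set $X$ is its union with its bounded complementary components. Note that $f(\wh X)\subset\wh{f(X)}$, and that $\wh X\cap J_f\subset X$ when $X\subset K_f$. For standard facts on rays and petals see \cite{M}.

\subsection{Bounded type Siegel disks}
Fix $d\ge3$. For $\theta$ of bounded type, let $\mathcal P(\theta)$ be the space of polynomials $g(z)=e^{2\pi i\theta}z+\cdots$ with $2\le\deg g\le d$. Let $Z_g$ be the Siegel disk at $0$, and $\phi_g:(\D,0)\to(Z_g,0)$ a Riemann map. By a theorem of Shishikura and Zhang \cite{Zh1}, $Z_g$ is a quasidisk, with constant depending only on $d$ and $\theta$, and $\partial Z_g$ contains a critical point.

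Up to rotations, $\phi_g|_{\ol\D}$ depends continuously on $g$, even where the degree drops (compare \cite{BCR}). Indeed, let $g_k\to g$. The disks $Z_{g_k}$ contain a fixed disk by Siegel's theorem. They lie in $\{|z|<R\}$ as soon as $|g_k|>R$ on $\{|z|=R\}$. Hence the $\phi_{g_k}$ are equicontinuous on $\ol\D$. Any limit linearizes $g$ and has a critical point in the image of $\partial\D$, so it parametrizes $\ol Z_g$.

A \emph{Zakeri polynomial} is a monic $g\in\mathcal P(\theta)$ of degree $d$ with all critical points on $\partial Z_g$. Its Julia set is connected. So, uniformly in $\theta$, its coefficients are bounded and $\diam Z_g$ is bounded below. An irrational number is \emph{eventually golden} if all but finitely many of its partial quotients equal $1$.

\begin{thm}[{\cite[Theorem A]{DLZ}}]\label{th:DLZ}
Let $g_n$ be Zakeri polynomials with eventually golden rotation numbers.

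\textup{(1)} Each $\ol Z_{g_n}$ lies in a closed $K$-quasidisk on which $g_n$ is injective, where $K$ depends only on $d$.

\textup{(2)} If $g_n\to g$, the rotation number of $g$ is irrational, and $\ol Z_{g_n}\to H_g$ in the Hausdorff topology, then $g$ is injective on $H_g$.
\end{thm}

\subsection{A maximum principle}
A holomorphic family $(g_s)_{s\in\D}$ in $\mathcal P(\theta)$ is \emph{regular} if the maps $\phi_{g_s}$ can be chosen so that $\phi_{g_s}(w)$ is holomorphic in $s$ for each $w\in\ol\D$. A function $u:\mathcal P(\theta)\to\mathbb R$ is \emph{admissible} if it is continuous, invariant under linear conjugacy, and subharmonic along regular families.

\begin{lem}\label{lem:max}
An admissible function is bounded above by its supremum over the Zakeri polynomials in $\mathcal P(\theta)$.
\end{lem}

\begin{proof}
For $b\in\C^{d-1}\sm\{0\}$ put
\[g_b(z)=e^{2\pi i\theta}\int_0^z\prod_{i=1}^{d-1}(1-b_it)\,dt,\qquad c_i=1/b_i.\]
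Scaling $b$ conjugates $g_b$ linearly. So the admissible function $u$ and the function $v(b)=\log\|b\|+\log\max\{|z|:z\in\ol Z_{g_b}\}$ are continuous on $\mathbb P^{d-2}$. Let $\epsilon>0$ and let $b^*$ maximize $u+\epsilon v$. It is enough to show that at $b^*$ every $c_i$ lies on the boundary of the Siegel disk.

Work in a small ball around $b^*$ in an affine chart. Call a continuous function $\psi$ \emph{strict} if, for some $\delta>0$, $\psi-\delta\|b\|^2$ is subharmonic along regular families. Since $\log\|b\|$ is strictly plurisubharmonic in the chart, $u+\epsilon v$ is strict.

\emph{Claim.} Let $I\subset\{1,\dots,d-1\}$, and let $X$ be a nonempty locally closed analytic set of dimension at least $|I|$ at each point. Suppose that for every $b\in X$ some $c_i$ with $i\in I$ lies on $\partial Z_{g_b}$. Then no strict function has a local maximum on $X$.

We use induction on $|I|$, the case $I=\emptyset$ being vacuous. Suppose $\psi|_X$ has a local maximum at $b^0$. After subtracting a small multiple of $\|b-b^0\|^2$, the maximum is strict. Choose $i\in I$ with $c_i\in\partial Z_{g_{b^0}}$.

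Assume first that $c_i$ is preperiodic at points $b^1\in X$ arbitrarily close to $b^0$. The relation $g_b^k(c_i)=g_b^l(c_i)$ which holds at $b^1$ defines an analytic set $X'\subset X$ of dimension at least $|I|-1$, on which $c_i\notin\partial Z_{g_b}$. If $b^1$ is close enough to $b^0$, then $\psi(b^1)$ exceeds the values of $\psi|_X$ on a fixed small sphere around $b^0$. So $\psi|_{X'}$ has a local maximum, contrary to the induction hypothesis.

Otherwise $X$ contains a nonconstant holomorphic disk through $b^0$ on which $c_i$ is never preperiodic. Call the corresponding maps $g_s$. The orbit of $c_i$ moves holomorphically, and by the $\lambda$-lemma so does its closure. This closure is therefore an invariant Jordan curve around $0$, passing through $c_i$, on which $g_s$ is conjugate to the rotation. Hence it equals $\partial Z_{g_s}$. With the normalization $\phi_{g_s}(1)=c_i$ we have $\phi_{g_s}(e^{2\pi ik\theta})=g_s^k(c_i)$, so the family is regular, by continuity and Cauchy's formula. Then $\psi$ is subharmonic on the disk and cannot have a strict maximum. This proves the claim.

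Now let $I$ be the set of $i$ with $c_i\in\partial Z_{g_{b^*}}$. Near $b^*$ no other critical point lies on the boundary. The claim, with $X$ the ball, gives $|I|>d-2$.
\end{proof}

\subsection{Three estimates}
Let $g_n\to g$ be polynomials with bounded type Siegel disks $Z_n$ at $0$, and suppose $\ol Z_n\to H$. Then $g(H)=H$. For $N\ge1$ put
\[Q_g(x,y)=\frac{g^N(x)-g^N(y)}{x-y}.\]
A point $x\in H$ is \emph{$N$-simple} if $Q_g(x,y)\neq0$ for all $y\in H$. In that case $g^i(x)$ is $(N-i)$-simple for $i<N$, and by compactness there is a disk $B$ around $x$ with
\begin{equation}\label{eq:simple}
B\cap g^{-N}(H)\subset H\quad\text{and}\quad B\cap g_n^{-N}(\ol Z_n)\subset\ol Z_n\ \text{ for large }n.
\end{equation}

From now on $f(z)=e^{2\pi i\theta}z+\cdots$ is a polynomial with $\theta=[a_1,a_2,\dots]$ irrational, and $d=\max(3,\deg f)$. Let $\Delta$ be its Siegel disk at $0$. In the Cremer case we put $\Delta=\partial\Delta=\{0\}$. Define
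\[\theta_n=[a_1,\dots,a_n,1,1,\dots],\qquad f_n(z)=f(z)+(e^{2\pi i\theta_n}-e^{2\pi i\theta})z,\qquad Z_n=Z_{f_n}.\]
Along a subsequence, $\ol Z_n$ converges to a continuum $H$ which contains $0$ and a critical point.

In the Siegel case $\theta$ is a Brjuno number \cite[Theorem I]{DLZ}, and the Brjuno sums of the $\theta_n$ tend to that of $\theta$. Hence the lower limit of the conformal radii of the $Z_n$ is at least that of $\Delta$ (\cite[Theorem 3]{ABC}; see \cite[\S1.2]{BCR}). It follows that $\phi_{f_n}$ converges in $\D$ to a Riemann map $\phi$ of $\Delta$. So in both cases every compact subset of $\Delta$ lies in $Z_n$ for large $n$, and $\ol\Delta\subset H$.

\begin{prop}\label{prop:H}
\textup{(1)} The only periodic point in $H$ is $0$.

\textup{(2)} For every $N$, the point $0$ is $N$-simple, and so is some point of $\partial\Delta$.

\textup{(3)} For every $\epsilon>0$ there is $\delta>0$ such that, for all $n$, any $x_1,x_2\in f_n^{-1}(Z_n)\sm Z_n$ with $|x_1-x_2|<\delta$ lie in one component of $\D(x_1,\epsilon)\sm\ol Z_n$.
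\end{prop}

\begin{proof}
Let $\mathcal Z$ be the set of Zakeri polynomials whose rotation number is one of the $\theta_n$. Every sequence in $\mathcal Z$ has a subsequence to which Theorem \ref{th:DLZ}(2) applies. By Lemma \ref{lem:max}, an upper bound on $\mathcal Z$ for an admissible function also holds for all $f_n$.

(1) Fix $p\ge1$. It suffices to bound on $\mathcal Z$ the admissible function
\[u(g)=\max_{z\in\ol Z_g}\log\Big|\frac z{g^p(z)-z}\Big|.\]
If it is unbounded, there are $g_n\in\mathcal Z$ with $g_n\to g$ and $\ol Z_{g_n}\to H_g$, where $H_g$ contains a zero $\beta$ of $(g^p(z)-z)/z$. The rotation number $\vartheta$ of $g$ is irrational, so $\beta\ne0$. The periodic point $\beta$ is not attracting, since no point of $Z_{g_n}$ is attracted to a cycle. By Theorem \ref{th:DLZ}(2) it is $N$-simple for every $N$.

Choose $l$ such that $\{jp\vartheta\}_{0\le j\le l}$ meets every arc of $\mathbb R/\mathbb Z$ of length $\frac12\dist(\vartheta,\mathbb Z)$. Let $\beta_n\to\beta$ be fixed points of $g_n^p$. They lie outside $\ol Z_{g_n}$; let $\tau$ be a shortest segment from $\beta_n$ to $\ol Z_{g_n}$. By \eqref{eq:simple}, the curves $g_n^{jp}(\tau)$, $0\le j\le l$, meet $\ol Z_{g_n}$ only at their tips. They all start at $\beta_n$ and their diameters tend to $0$.

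The tips cut $\partial Z_{g_n}$ into open arcs, and the curves separate from $\infty$ all of these except one arc $A$. Let $\omega$ be the harmonic measure on $\partial Z_{g_n}$ seen from $\infty$. By Beurling's estimate, $A'=\partial Z_{g_n}\sm A$ satisfies $\omega(A')\to0$. By the choice of $l$ we have $A\cap g_n(A)=\emptyset$, so $A\subset g_n(A')$. On the other hand, the harmonic measure of the larger set $g_n^{-1}(\ol Z_{g_n})$ is $g_n^*\omega/d$, and on $\partial Z_{g_n}$ it is at most $\omega$. Thus $\omega(A)\le\omega(g_n(A'))\le d\,\omega(A')\to0$, which contradicts $\omega(A)+\omega(A')=1$.

(2) Put $m_g(x)=\min_{y\in\ol Z_g}|Q_g(x,y)|$. For $0\le r<1$ the function
\[u_r(g)=-\int_0^1\log m_g\big(\phi_g(re^{2\pi it})\big)\,dt\]
is admissible. We claim that on $\mathcal Z$
\begin{equation}\label{eq:mean}
u_r\le\frac12\log\frac1{1-r}+C,
\end{equation}
with $C$ independent of $r$.

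Let $g\in\mathcal Z$, $D=d^N-1$ and $x=\phi_g(re^{2\pi it})$. The harmonic function $\log|(g^N)'\circ\phi_g|$ vanishes at $0$ and is uniformly bounded above. So there is $\delta\in(0,\frac12)$, independent of $g$ and $r$, such that the set of $t$ with $|(g^N)'(x)|<\delta$ has measure at most $1/(4D)$. Outside this set $m_g(x)$ is uniformly bounded below, by compactness and Theorem \ref{th:DLZ}(2). On this set $|x|$ is bounded below. The polynomial $Q_g(\cdot,y)$ is monic of degree $D$ and has no zero in $Z_g$, so Koebe's theorem gives
\[m_g(x)\ge\dist(x,\partial Z_g)^D\ge\big(\tfrac14(1-r)^2|x|\big)^D.\]
This proves \eqref{eq:mean}, which then holds for all $f_n$.

The functions $m_{f_n}$ converge to the locally Lipschitz function $m(x)=\min_{y\in H}|Q_f(x,y)|$. Taking $r=0$ gives $m(0)>0$. In the Siegel case, suppose $m=0$ on $\partial\Delta$. Then
\[m(\phi(w))\le C_1\dist(\phi(w),\partial\Delta)\le C_2(1-|w|)|\phi'(w)|.\]
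So the mean of $-\log m\circ\phi$ over $\{|w|=r\}$ is at least $\log\frac1{1-r}-C_3$. By Fatou's lemma this contradicts \eqref{eq:mean} for $r$ near $1$.

(3) For $y\in Z_g$ let $R_y(x)$ be the branch of $\sqrt{1-y/x}$ on $\wh\C\sm Z_g$ with $R_y(\infty)=1$. Consider
\begin{equation}\label{eq:john}
\frac{|y|\,|R_y(x_1)-R_y(x_2)|^2}{|x_1-x_2|},\qquad y\in Z_g,\quad x_1,x_2\in g^{-1}(Z_g)\sm Z_g.
\end{equation}
This is the modulus of a holomorphic function which vanishes when $x_1$ or $x_2$ is $\infty$. For $r<1$, take the maximum of its $\log^+$ over all $y,x_1,x_2$ with $y,g(x_1),g(x_2)\in\phi_g(r\ol\D)$. The result is admissible, because along a regular family the $x_i$ are roots of polynomials with holomorphic coefficients.

By \eqref{eq:mean} with $N=1$ and $r=0$, we have $|x_i|\ge c>0$ on $\mathcal Z$ and for the $f_n$. For $g\in\mathcal Z$ the points $x_i$ lie outside the quasidisk of Theorem \ref{th:DLZ}(1). So they are joined outside its interior by an arc of diameter $O(|x_1-x_2|)$. If $|x_1-x_2|$ is small, then $R_y^2$ varies by $O(|x_1-x_2|)$ on this arc, and $R_y$ by $O(|x_1-x_2|^{1/2})$. Hence \eqref{eq:john} is uniformly bounded on $\mathcal Z$, and therefore for all $f_n$. By continuity we may allow $y\in\ol Z_n$.

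Let $\epsilon<c/2$, and suppose $x_1,x_2$ lie in different components of $B\sm\ol Z_n$, where $B=\D(x_1,\epsilon)$. Then some crosscut of $B$ contained in $\ol Z_n$ separates them. Let $y_1,y_2$ be its endpoints, and let $R_i^*$ be the branch of $\sqrt{1-y_i/x}$ on $B$ that agrees with $R_{y_i}$ at $x_1$. Both $|y_i|$ and $|R_{y_i}(x_1)|$ are bounded below in terms of $\epsilon$. So if $|x_1-x_2|$ is small, the bound on \eqref{eq:john} forces $R_{y_i}(x_2)=R_i^*(x_2)$ rather than $-R_i^*(x_2)$. But $R_{y_1}/R_{y_2}$ extends to a branch of $\sqrt{(x-y_1)/(x-y_2)}$ on the complement of the crosscut, and this branch changes sign relative to $R_1^*/R_2^*$ across the crosscut. This is a contradiction.
\end{proof}

Theorem \ref{th:H} follows from part (1). For periodic Siegel disks, apply it to an iterate.

\section{Separating a fixed point from a neutral point}

We keep the notation $f,f_n,Z_n,H,\Delta$. Throughout this section $K_f$ is connected and $\beta\ne0$ is a fixed point of $f$. Our aim is the following.

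\begin{prop}\label{prop:sep}
There is a closed set $\Gamma\not\ni\beta$ with $f(\Gamma)\subset\Gamma$ such that the closure of the component of $\C\sm\Gamma$ containing $\beta$ does not contain $\partial\Delta$.
\end{prop}

We shall use the separation theorem of Goldberg and Milnor (\cite{GM}; see \cite{Ki}): any two distinct bounded periodic Fatou components or Cremer points are separated by two periodic rays with a common landing point.

\subsection{A coding tree}
Words are taken in the alphabet $\{1,2\}$, and $|w|$ is the length of $w$.

\begin{lem}\label{lem:tree}
There are an iterate $F$ of $f$, points $z(w)$, and continua $E(w)$ for nonempty $w$, with the following properties.

\textup{(1)} The point $a=z(\emptyset)$ is not in $P_f$, and it is joined to $H$ by a continuum in $F^{-1}(H)$.

\textup{(2)} $E(w_1\dots w_k)$ contains $z(w_1\dots w_{k-1})$ and $z(w_1\dots w_k)$. For each letter $i$ we have $F(z(iw))=z(w)$, $F(E(iw))=E(w)$ and $F^2(E(i))\subset H$.

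\textup{(3)} Distinct words of the same length have distinct points $z(w)$.

\textup{(4)} There is $M$ such that, for each $k$, at most $M$ of the hulls $\wh{E(w)}$ with $|w|=k$ contain a critical value of $F$.
\end{lem}

\begin{proof}
\emph{Two paths.} By Proposition \ref{prop:H}(1) and the separation theorem, the invariant set $\wh H$ meets no periodic Fatou component other than $\Delta$. There are finitely many critical orbits, so we can fix $j$ with
\begin{equation}\label{eq:j}
f^j(v)\in(H\cap J_f)\cup\Delta\quad\text{for every $v\in P_f$ whose orbit meets $\wh H$.}
\end{equation}
A \emph{bubble of generation $k$} is a Fatou component of $f_n$ which first reaches $Z_n$ after $k$ steps.

At a critical point on $\partial Z_n$, the disk $Z_n$ touches a bubble of generation $1$. Join $0$ to a preimage $0'$ of $0$ in this bubble by a path $\eta$ through the point of contact. Let $\zeta$ be a lift of $\eta$ by $f_n^j$ starting at $0$, and let $a_n$ be its endpoint. Along a subsequence $a_n\to a$. The point $f^j(a)$ is a preimage of $0$ other than $0$. Since $0$ is $1$-simple, $f^j(a)\notin H$, and so $a\notin P_f$ by \eqref{eq:j}. Put $F=f^{j+2}$. A Hausdorff limit of the paths $\zeta$ gives (1).

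For large $n$, choose lifts $\zeta^1,\zeta^2$ of $\zeta$ by $f_n$ which start at $0$ and $0'$ and have distinct endpoints. Lift $\zeta^1$ and the concatenation $\eta\cdot\zeta^2$ by $f_n^{j+1}$, starting at $a_n$. We obtain paths $\gamma_n^1,\gamma_n^2$ from $a_n$ to distinct points $a_n^1,a_n^2\in f_n^{-j-2}(a_n)$. Apart from finitely many points, they lie in bubbles of generations $j+1,\dots,2j+3$. We may assume that $\gamma_n^1\cup\gamma_n^2$ converges to a continuum $\Lambda\subset F^{-2}(H)$ and that $a_n^i\to a^i$. Since $a\notin P_f$, we have $a^1\neq a^2$.

The set $f^j(\Lambda)$ lies in a limit of closed bubbles of generations $1,\dots,j+3$. So it misses $\Delta$, and by \eqref{eq:simple} it misses a $(j+3)$-simple point of $\partial\Delta$. That point is in $J_f$, hence outside the hull of $f^j(\Lambda)$. Therefore $f^j(\wh\Lambda)\cap\Delta=\emptyset$. Together with \eqref{eq:j} this gives
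\begin{equation}\label{eq:Lambda}
\wh\Lambda\cap f^{-j}(0)=\emptyset,\qquad P_f\cap\wh\Lambda\subset J_f\cap f^{-j}(H).
\end{equation}

\emph{The tree.} Put $Y_n=f_n^{-j}(Z_n)$. This open set misses the paths $\gamma_n^i$, and every point of $f^{-j}(H)$ is a limit of points of $Y_n$. By a diagonal argument there are homeomorphisms $h_n$ of $\C$, tending uniformly to the identity, such that $h_n$ sends $a_n,a_n^1,a_n^2$ to $a,a^1,a^2$, and each $v\in P_f\cap\wh\Lambda$ lies in $h_n(Y_n)$ for large $n$. Then, for each $k$, the paths $h_n\circ\gamma_n^i$ avoid the critical values of $F^k$ when $n$ is large.

Set $\gamma_n(i)=h_n\circ\gamma_n^i$. Inductively, let $\gamma_n(w_1\dots w_k)$ be the lift of $\gamma_n(w_k)$ by $F^{k-1}$ which starts at the endpoint of $\gamma_n(w_1\dots w_{k-1})$. By uniqueness of lifts, distinct words of the same length give distinct endpoints. Along a subsequence, for every $w$ the endpoint of $\gamma_n(w)$ is eventually a constant $z(w)$, and $\gamma_n(w)$ converges to a continuum $E(w)$. This gives (2) and (3).

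\emph{Proof of \textup{(4)}.} Let $z$ be a critical value of $F$ in $\wh{E(w)}$, where $|w|=k+1$, and put $x=F^k(z)$. By \eqref{eq:Lambda}, $z\in J_f$, so $z\in E(w)$. Choose a Jordan domain $W\supset\wh\Lambda$ whose closure contains no point of $f^{-j}(0)$ and no critical value of $F^k$ outside $\wh\Lambda$. For large $n$, each critical value of $F^k$ in $W$ is joined within $h_n(Y_n)$ to a point of $h_n(f_n^{-j}(0))$, which lies outside $\ol W$. Hence every loop in $W\sm h_n(Y_n)$ has all critical values of $F^k$ in its unbounded complementary component, and so is null-homotopic in their complement.

Apply Proposition \ref{prop:H}(3) near the points $f^i(x)$, $j\le i\le2j+2$, and pull back by $f_n^i$. For each $\epsilon>0$ we obtain a neighborhood of $x$ in which, for large $n$, the bubbles of generations $j+1,\dots,2j+3$ are covered by at most $L$ domains. These domains have diameter less than $\epsilon$ and miss $Y_n$, and $L$ depends only on $d$ and $j$. If $\gamma_n^i(t)$ and $\gamma_n^i(t')$ lie in the same domain, the previous paragraph shows that the part of $\gamma_n(i)$ between $t$ and $t'$ is homotopic to a small arc. So each lift of $\gamma_n(i)$ by $F^k$ takes nearby values at $t$ and $t'$.

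Select one parameter for each $i$ and each domain visited. Whenever $z\in E(w)$ and $|w|=k+1$, the path $\gamma_n(w)$ is near $z$ at one of these at most $2L$ parameters. Distinct lifts take distinct values at a given parameter, and at most $\deg_zF^k$ of these values are near $z$. So there are at most $2L\deg_zF^k$ such words. Finally, the orbit of $z$ enters $H$, so it passes through each critical point at most once, and $\deg_zF^k\le d^d$.
\end{proof}

\subsection{A periodic branch}

\begin{lem}\label{lem:spoke}
There are a repelling periodic point $p$, a continuum $S_0$ joining $p$ to $H$, and a compact set $\Gamma_0\supset S_0\cup H$ with $f(\Gamma_0)\subset\Gamma_0$ and $\beta\notin\Gamma_0$. Moreover, for some $N_0$ the closure of $S_0\sm f^{-N_0}(H)$ is disjoint from $H$.
\end{lem}

\begin{proof}
We first find a subshift on which the sets $E(w)$ shrink exponentially. Fix large integers $k_0$ and $k_1$. Forbid each word $w$ with $|w|\ge k_0$ for which $\wh{E(w)}$ contains a critical value of $F$.

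For $|u|=k_0$ choose a Jordan domain $W_u\supset\wh{E(u)}$, and let $W_{wu}$ be the component of $F^{-|w|}(W_u)$ containing $E(wu)$. Take $W_u$ so thin that $W_{wu}$ contains no critical value of $F$ whenever $|w|\le k_1$ and no suffix of $wu$ has been forbidden. For $|w|>k_1$, forbid $wu$ as well if $W_{wu}$ is mapped conformally onto $W_u$ and either contains a critical value of $F$ or has area greater than $(2/3)^{|w|}$.

For given $u$ and $|w|$, these conformal pullbacks are disjoint by Lemma \ref{lem:tree}(3), and they lie in a fixed disk. So the number $b_l$ of forbidden words of length $l$ is zero for $l<k_0$, at most $M$ for $l\le k_0+k_1$, and at most $C(k_0)(3/2)^l$ for larger $l$. Choosing first $k_0$ and then $k_1$ large, we get $\sum b_l(3/5)^l\le1/5$. The number $n_k$ of words of length $k$ with no forbidden subword satisfies
\[n_{k+1}\ge2n_k-\sum_{l\le k+1}b_l\,n_{k+1-l},\]
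and induction gives $n_{k+1}\ge\frac53n_k$. Hence the subshift $\Sigma$ of sequences with no forbidden subword has positive entropy. If $wu$ occurs in $\Sigma$, then $W_{wu}$ is mapped conformally onto $W_u$, by induction on $|w|$. By Koebe's theorem, with $\kappa=\sqrt{2/3}$, all words $w$ occurring in $\Sigma$ satisfy
\begin{equation}\label{eq:exp}
\diam E(w)\le C\kappa^{|w|},\qquad|(F^{|w|})'(z(w))|\ge C^{-1}\kappa^{-|w|}.
\end{equation}

Thus $\pi(\omega)=\lim z(\omega_1\dots\omega_k)$ is continuous on $\Sigma$, and $F\circ\pi=\pi\circ\sigma$, where $\sigma$ is the shift. Let $\nu$ be an ergodic measure of positive entropy on $\Sigma$, and put $\mu=\pi_*\nu$. The point $F^i(z(\omega_1\dots\omega_k))$ is within $O(\kappa^{k-i})$ of $\pi(\sigma^i\omega)$. So \eqref{eq:exp} and Birkhoff's theorem give $\int\log\max(|F'|,\epsilon)\,d\mu\ge\log(1/\kappa)$ for every $\epsilon>0$. That is, $\mu$ has positive Lyapunov exponent.

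Also $\mu(\{\beta\})=0$. Otherwise $\beta$ would be repelling and $\pi\equiv\beta$ on the support of $\nu$. Since $F$ is injective near $\beta$, Lemma \ref{lem:tree}(3) shows that each long word occurring in this support would have at most one extension to the left. The entropy would then be zero.

By Pesin theory \cite[\S11.2]{PU}, along almost every backward orbit the inverse branches of the iterates of $F$ are defined on a common disk, and their images shrink to points. Together with \eqref{eq:exp} and Poincar\'e recurrence, this yields $\omega\in\Sigma$, integers $k,l\ge1$, and a disk $B\not\ni\beta$ centered at $z_0=z(\omega_1\dots\omega_k)$, such that:
\begin{itemize}
\item $\omega$ and $\sigma^l\omega$ have the same first $k$ letters;
\item for both sequences, the sets $E(w)$ of all prefixes $w$ longer than $k$ lie in the concentric disk of half the radius;
\item the branch $\psi$ of $F^{-l}$ sending $\pi(\sigma^l\omega)$ to $\pi(\omega)$ is defined on $B$, and $\psi(B)\Subset B$.
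\end{itemize}
The connected set $\{\pi(\omega)\}\cup\bigcup_{i>k+l}E(\omega_1\dots\omega_i)$ is mapped into $B$ by $F^l$, so it lies in $\psi(B)$. Hence $\psi(z_0)=z(\omega_1\dots\omega_{k+l})$. The continuum $E=\bigcup_{k<i\le k+l}E(\omega_1\dots\omega_i)\subset B$ therefore contains both $z_0$ and $\psi(z_0)$.

Let $p$ be the fixed point of $\psi$. By Lemma \ref{lem:tree} there is $N_0$ such that $f^{-N_0}(H)$ contains $E$ and a continuum $E_0$ joining $H$ to $z_0$. Put
\[S_0=E_0\cup\bigcup_{i\ge0}\psi^i(E)\cup\{p\},\qquad\Gamma_0=f^{-N_0}(H)\cup\bigcup_{i\ge0}f^i(S_0).\]
Since $F^l(S_0)\subset S_0\cup f^{-N_0}(H)$, the set $\Gamma_0$ is compact. Each of its points lies in the cycle of $p$ or eventually maps into $H$. So $\beta\notin\Gamma_0$. The last assertion holds after increasing $N_0$, because $p\notin H$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:sep}}
Let $R$ be a periodic ray landing at $p$, and put $\Gamma_1=\Gamma_0\cup\bigcup_if^i(R)$. Fix $N>1+1/\dist(\theta,\mathbb Z)$ and set $\Gamma=f^{-N-1}(\Gamma_1)$. Let $G$ and $G_1$ be the components of $\C\sm\Gamma$ and $\C\sm f^{-1}(\Gamma_1)$ containing $\beta$. Then $f^i(G)\subset G_1$ for $0\le i\le N$. Take an $(N+N_0+1)$-simple point $x\in\partial\Delta$. We suppose that $x\in\ol G$ and derive a contradiction.

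Let $S$ be the closure of the unbounded component of $(S_0\cup R)\sm H$. It is a connected subset of $\Gamma_1$ which meets $H$. By \eqref{eq:simple} and Lemma \ref{lem:spoke}, it contains none of the points $f^i(x)$, $0\le i\le N+1$.

Choose $z\in G$ very close to $x$, and a continuum $T\subset G_1$ containing $z,f(z),\dots,f^N(z)$ in its interior. For large $n$, let $\tau$ be a shortest segment from $z$ to $\ol Z_n$, and put
\[T_n=T\cup\bigcup_{i=0}^Nf_n^i(\tau).\]
By \eqref{eq:simple}, $T_n$ meets $\ol Z_n$ only at the $N+1$ tips of the curves $f_n^i(\tau)$, and it stays connected when they are removed. Moreover, $T_n\cup f_n(T_n)$ keeps a definite distance from $S$.

So for large $n$ a thin neighborhood of $S$ contains an arc $\rho$ which avoids $T_n\cup f_n(T_n)$ and runs outside $\ol Z_n$ from $\infty$ to a point $y\in\partial Z_n$. Let $\rho'$ be a lift of $\rho$ by $f_n$ ending at the preimage $y'\in\partial Z_n$ of $y$. Then $\rho\cup\{\infty\}\cup\rho'$ contains a crosscut of $\wh\C\sm\ol Z_n$ from $y$ to $y'$ which misses $T_n$. Hence all the tips lie in one component of $\partial Z_n\sm\{y,y'\}$.

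In the linearizing coordinate these two arcs have lengths $\theta_n$ and $1-\theta_n$. The tips are $N+1$ consecutive points of an orbit of the rotation, so they meet the closures of both arcs. This is the desired contradiction. \qed

\section{Stable points}

In this section $f$ is any polynomial of degree $d\ge2$ with connected Julia set. We give a criterion for stability and verify it at preimages of periodic points. Note that stability is the same for $f$ and for its iterates, and that preimages of stable points are stable.

\subsection{A criterion}
Call a bounded simply connected domain $V$ \emph{nice} if $f^n(\partial V)\cap\ol V=\emptyset$ for all $n\ge1$.

\begin{lem}\label{lem:nice}
Let $x\in J_f$ be non-periodic. Suppose $x$ has arbitrarily small nice neighborhoods $V$ such that no nondegenerate continuum through $x$ lies in infinitely many pullbacks of $V$. Then $x$ is stable.
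\end{lem}

\begin{proof}
Fix such a $V$ whose closure contains no non-repelling periodic point. Its pullbacks are nested or disjoint, and those of positive order that meet $V$ are compactly contained in $V$. It meets no Siegel disk, since otherwise some point of $\partial V$ would be rotated into $V$. So no orbit in the Fatou set visits $V$ infinitely often. Consequently, the inradii of the pullbacks of $V$ tend to $0$ as the order tends to infinity.

A pullback $L$ of order $n\ge1$ is a \emph{landing domain} if $f^i(L)\cap V=\emptyset$ for $0<i<n$. It is a \emph{return domain} if moreover $L\subset V$. The sets $f(L),\dots,f^n(L)$ are disjoint, so $f^n:L\to V$ has degree at most $d^d$. Its critical values are among the finitely many points at which critical orbits first land in $V$. Let $Q\subset V$ be a compact set containing a disk $D$ around $x$ and all return domains that contain one of these points.

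Let $Y\subset V$ be a pullback of a disk contained in $D$. Follow $Y$ under the first return map until it first lies in $Q$, and pull $V$ back along this orbit. The first step of the pullback has degree at most $d^d$. All further steps are conformal, because they start inside return domains free of critical values. So the hyperbolic diameter of $Y$ in $V$ is uniformly bounded. Together with the remark on inradii, this gives:

\smallskip
$(*)$ Given $\epsilon$ and $m$, there is $n_*$ with the following property. Let $Y$ be a pullback of a disk in $D$, of order at least $n$, with $\diam Y\ge\epsilon$. If $Y$ lies in a pullback of $V$ of order $n$ and degree at most $m$, then $n\le n_*$.
\smallskip

Suppose $x$ is not stable. Then there are pullbacks $Y_k$ of disks shrinking to $x$ whose closures converge to a nondegenerate continuum $Y$. Their orders tend to infinity. For each $t$ the diameters of the sets $f^t(Y_k)$ are bounded below, so by $(*)$ their landing times in $V$ are bounded. After passing to a subsequence, the successive times $t_1<t_2<\cdots$ at which $Y_k$ visits $V$, and the return domains $L_i\supset f^{t_i}(Y_k)$, are each independent of $k$ for large $k$. The same argument applies to smaller nice neighborhoods, so the sets $f^{t_i}(Y)$ accumulate at $x$.

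Suppose $L_i\notin\{L_1,\dots,L_{i-1}\}$. Let $L$ be the pullback of $L_i$ of order $t_i$ that contains $Y_k$. Since $t_i$ is the time of the first visit to $L_i$, the sets $L,f(L),\dots,f^{t_i}(L)$ are disjoint. So $f^{t_{i+1}}:L\to V$ has degree at most $d^{2d}$. By $(*)$ this happens for only finitely many $i$. Thus only finitely many return domains occur.

Shrink $V$ slightly to a smooth Jordan domain, and restrict the return map to these finitely many domains. We get a generalized polynomial-like map whose non-escaping set contains the continuum $f^{t_1}(Y)$. It is quasiconformally conjugate to a polynomial \cite[\S7]{LM}. By the solution of the Branner--Hubbard conjecture \cite{KS,QY}, every nondegenerate component of its non-escaping set is eventually periodic. So the sets $f^{t_i}(Y)$ eventually lie in a cycle of nondegenerate components, and one of these contains $x$. This component lies in infinitely many pullbacks of $V$, contrary to the hypothesis.
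\end{proof}

\subsection{Around periodic points}
We need two known theorems.

\begin{thm}[{\cite[Theorem 7.5.2]{BFMOT}}]\label{th:fixed}
Let $X\subset J_f$ be a nondegenerate continuum with $f(X)\subset X$. Then $\wh X$ contains an invariant parabolic Fatou component or a fixed point at which no fixed ray lands.
\end{thm}

\begin{thm}[\cite{RY}]\label{th:RY}
Let $U$ be a bounded fixed attracting or parabolic Fatou component. Then $\partial U$ is a Jordan curve, and $K_f\sm U$ is a disjoint union of continua $L_y$, $y\in\partial U$, with $L_y\cap\ol U=\{y\}$. If $L_y\neq\{y\}$, then $L_{f^n(y)}$ contains a critical point for some $n\ge0$.
\end{thm}

In particular, $\partial U$ contains infinitely many repelling periodic points. Using the local inverse branch at such a point $p$, of period $l$, we get an arc $\gamma\subset U\cup\{p\}$ ending at $p$ with $f^l(\gamma)\sm\gamma\Subset U$. We call $\gamma$ an \emph{internal arc}.

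\begin{prop}\label{prop:periodic}
Let $\beta$ be a repelling or parabolic fixed point at which a fixed ray lands. Then every point $\beta'\in f^{-1}(\beta)\sm\{\beta\}$ is stable.
\end{prop}

\begin{proof}
Let $\psi$ be the local inverse of $f$ at $\beta$. If $\beta$ is repelling, let $B_k$ be linearization disks decreasing to $\beta$. If $\beta$ is parabolic, let $B_k=\{\operatorname{Re}w<-k\}$, where $w=\mathrm{const}\cdot(z-\beta)^{-q}$ is the usual coordinate in which $f$ reads $w\mapsto w+1+o(1)$. This is a union of repelling petals. In both cases, for large $k$, we have $\psi(B_k)\subset B_k$ and:

\smallskip
$(**)$ The orbit of a point outside $B_k$ and close enough to $\beta$ avoids $B_k$ and stays as close to $\beta$ as we wish.
\smallskip

Let $N_k$ be the $1/k$-neighborhood of $f^{-1}(\beta)\sm\{\beta\}$, and put $O_k=\bigcup_{n\ge0}f^{-n}(B_k\cup N_k)$. Let $V_k$ be the union of the components of $O_k$ that meet $B_k$. Then $X=\bigcap_k\ol{V_k}$ is a continuum containing $\beta$.

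Call a set \emph{remote} if it misses $O_k$ for large $k$. Compact subsets of the Fatou set are remote, so $X\subset J_f$. Closed forward invariant sets not containing $\beta$ are also remote. If $A\not\ni\beta$ is closed and remote, then $X$ lies in the closure of the component of $\C\sm A$ containing $\beta$.

We check that $f(X)\subset X$. Given $k$, by $(**)$ every small disk $D$ around $\beta$ satisfies $D\cap O_k\subset B_k$. For large $k'$ we have $f(O_{k'})\subset O_k\cup D$. By connectedness $f(V_{k'})\subset V_k\cup D$, and the assertion follows.

\emph{Claim: $X=\{\beta\}$.} If not, Theorem \ref{th:fixed} leaves three cases.

(a) $\wh X$ contains an attracting fixed point or an invariant parabolic component. Then $X\supset\partial U$ for a fixed non-Siegel component $U$. Take two repelling periodic points of $\partial U$ other than $\beta$. Their external rays and internal arcs, joined by a compact arc in $U$, form a closed remote set which separates $\partial U$. This is impossible.

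(b) $\wh X$ contains an irrationally neutral fixed point. Then $X$ contains that point or the boundary of its Siegel disk. This contradicts Proposition \ref{prop:sep}.

(c) $X$ contains a repelling or parabolic fixed point $\xi$ whose rays are not fixed. These rays together with $\xi$ form a remote set, so $X\sm\{\xi\}$ lies in one of the sectors they bound. Near $\xi$, the map $f$ sends this sector into another one. This contradicts $f(X)\subset X$, and the claim is proved.

Now fix $k$ so large that $\ol{V_k}$ is very close to $\beta$. Then $\psi(V_k)\subset V_k$, and the sets $\psi^j(\ol{V_k})$ decrease to $\{\beta\}$. In the parabolic case, any other point of their intersection would converge to $\beta$ within $\ol{V_k}$ along an attracting direction, which $(**)$ excludes.

The set $\psi^j(V_k)$ contains some $B_{k'}$. Let $D$ be a disk around $\beta$ so small that $(**)$, for $k'$, applies on $\ol D$. Let $W$ be the domain obtained by filling the holes of $\psi^j(V_k)\cup D$. A point of $\partial W$ lies in $\ol D\sm B_{k'}$ or in $\psi^j(\partial V_k)$. In the first case its orbit stays near $\beta$. In the second case its orbit stays in $\ol{V_k}$ until it reaches $\partial V_k$, and avoids $O_k$ from then on. So the orbit of $\partial W$ never enters $N_k$.

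For large $j$, the component $V$ of $f^{-1}(W)$ containing $\beta'$ is arbitrarily small, and $\ol V\subset N_k$. Hence $V$ is nice. The orbit of $\beta'$ never returns to $V$, so Lemma \ref{lem:nice} applies.
\end{proof}

\section{Proofs of Theorems \ref{th:main} and \ref{th:stable}}

\begin{proof}[Proof of Theorem \ref{th:stable}]
Applying Proposition \ref{prop:periodic} to iterates, we see that every non-periodic point which lands on a repelling or parabolic cycle is stable. Let $\beta$ be a repelling periodic point, which we may assume fixed. A pullback of a small linearization disk at $\beta$ either lies in that disk or is a pullback of a small neighborhood of a point of $f^{-1}(\beta)\sm\{\beta\}$. So $\beta$ is stable.

Now let $U$ be a bounded periodic non-Siegel component, which we may assume fixed. Suppose that a non-periodic point $x\in\partial U$ is not stable. For given $\epsilon$, the points all of whose neighborhoods have a pullback of diameter at least $\epsilon$ form a closed forward invariant set. So no point of the orbit closure $A\subset\partial U$ of $x$ is stable.

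We claim that $A$ contains no periodic point. By the separation theorem, a cycle in $\partial U$ is repelling or parabolic, so $A$ contains none of its non-periodic preimages. Hence, if $f^n(x)$ is close to the cycle, then $f^{n-1}(x),\dots,x$ are its successive local preimages. Local preimages of a Julia point near the cycle stay near the cycle. So if the orbit of $x$ accumulated on the cycle, $x$ would belong to it. This proves the claim.

Let $T\subset\ol U$ be a closed forward invariant disk around the attracting fixed point, or a closed attracting petal, whose interior absorbs every compact subset of $U$. Take a repelling periodic point $p\in\partial U$, an internal arc from $T$ to $p$, and an external ray landing at $p$. Let $\Gamma$ be the union of $T$, the forward orbits of this arc and this ray, and the closed exterior of an equipotential. Then $\Gamma$ is closed, connected and forward invariant, and it misses $A$. For $y\in A$, let $P_n(y)$ be the component of $\C\sm f^{-n}(\Gamma)$ containing $y$. It is bounded and simply connected.

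We show that the continuum $\Phi(y)=\bigcap_n\ol{P_n(y)}\subset K_f\sm U$ is a point. Given $y'\in\partial U\sm\{y\}$, choose two iterated preimages of $p$ which separate $y$ from $y'$ in $\partial U$. For large $n$, the set $f^{-n}(\Gamma)$ contains rays landing at them and an arc joining them through $U$. This curve separates $y$ from $L_{y'}$. Hence $\Phi(y)\subset L_y$. The orbit of $y$ is infinite, so by Theorem \ref{th:RY} the set $L_{f^i(y)}$ is a point for large $i$. Since $f^i(\Phi(y))\subset\Phi(f^i(y))$, we get $\Phi(y)=\{y\}$.

By compactness there is $s$ with $\ol{P_s(y)}\cap\Gamma=\emptyset$ for all $y\in A$. So for $n\ge s$ the set $\ol{P_n(x)}$ misses $f^{-(n-s)}(\Gamma)$, which contains $f^t(\partial P_n(x))$ for all $t\ge s$. For $1\le t<s$ and large $n$, the sets $f^t(\ol{P_n(x)})$ and $\ol{P_n(x)}$ are disjoint, as $x$ is not periodic. Thus $P_n(x)$ is nice. Its pullbacks containing $x$ are among the pieces $P_{n'}(x)$, which shrink to $x$. By Lemma \ref{lem:nice}, $x$ is stable, a contradiction.
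\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Passing to an iterate, we may assume that all periodic Fatou components are fixed. It suffices to treat the iterated preimages of one bounded fixed non-Siegel component $U$.

We first reduce to the connected case. The component $K_0$ of $K_f$ containing $U$ is the filled Julia set of a polynomial-like restriction of $f$, which is conjugate to a polynomial with connected Julia set \cite{DH}. If the preimages of $U$ shrink within $K_0$, then they shrink within each component of $f^{-n}(K_0)$, for every $n$. By \cite[Theorem 1.1]{Ze}, only finitely many components of $K_f$ have diameter greater than $\epsilon$. So we may assume that $K_f$ is connected.

Let $U'\neq U$ be a component of $f^{-1}(U)$. It is a Jordan domain. No periodic point lies on $\partial U'$. Indeed, such a point would be a non-critical point of the Jordan curve $\partial U$, and near it $f^{-1}(U)$ coincides with $U$. So each point of $\partial U'$ either maps to a non-periodic point of $\partial U$ or is a non-periodic preimage of a repelling or parabolic cycle. In both cases it is stable.

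By compactness there is $\delta>0$ such that all pullbacks of the disks $\D(x,\delta)$, $x\in\partial U'$, have diameter less than $\epsilon/3$. Each critical orbit meets $U'$ at most once. Choose a closed Jordan disk $E\subset U'$ containing $P_f\cap U'$ in its interior, and so large that each point of $U'\sm E$ is joined to $E$ by a path in $U'\cap\D(x,\delta)$ for some $x\in\partial U'$.

Let $W$ be a pullback of $U'$ of order $n$. The degree of $f^n:W\to U'$ is bounded, since the intermediate components are distinct. Hence $E_W=W\cap f^{-n}(E)$ is connected and has bounded hyperbolic diameter in $W$. It follows that $\diam E_W\le C\sqrt{\operatorname{area}W}$, with $C$ independent of $W$. Lifting the paths above, we see that every point of $W$ is within $\epsilon/3$ of $E_W$. Thus
\[\diam W\le\tfrac23\epsilon+C\sqrt{\operatorname{area}W}.\]
The domains $W$ are disjoint subsets of $K_f$, so the right side exceeds $\epsilon$ for only finitely many of them.
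\end{proof}

\end{document}
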